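\documentclass[a4paper,12pt,reqno]{amsart}
\usepackage{amsmath,amssymb,geometry,hyperref}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\theoremstyle{remark}
\newtheorem{rem}[thm]{Remark}
\numberwithin{equation}{section}
\newcommand{\E}{\mathbb E}
\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\Z}{\mathbb Z}
\newcommand{\eps}{\varepsilon}
\newcommand{\LL}{\mathcal L}
\newcommand{\PP}{\mathsf P}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}

\begin{document}

\title[A random Painlev\'e 2 Lax operator]
{Painlev\'e 2 Lax operator with a random potential and universality at
merging points for arbitrary $\beta$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We study $\beta$-ensembles on the circle in the double scaling regime where
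two edges of the spectrum merge. For every $\beta>0$ we prove that the local
statistics at the merging point converge, and that the limit is the same for
all analytic potentials with one quadratic critical point. The limit is the
spectrum of a random Dirac operator. This operator is the time part of the
Jimbo--Miwa Lax pair of Painlev\'e 2, with the Painlev\'e transcendent
replaced by a random path whose Gibbs weight is the Painlev\'e action. We
construct this path, prove that its law is unique, and obtain it as the
scaling limit of the Verblunsky coefficients of the Gross--Witten--Wadia
ensemble. Universality follows from a local law at the critical point, which
we derive from the loop equations.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

The Painlev\'e 2 equation governs two scaling limits of unitary invariant
random matrices. It gives the law of the largest eigenvalue, and its Lax pair
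gives the correlation kernel at a point where two edges of the spectrum merge.
Berg\`ere and Eynard \cite{BE} showed that the determinantal formulas of a Lax
pair satisfy loop equations. Iwaki and Marchal \cite{IM} used these equations
to identify the formulas of Painlev\'e 2 with the output of the topological
recursion, and the other Painlev\'e equations were treated in \cite{IMS}. Loop
equations hold for a log-gas at any inverse temperature $\beta$, whereas the
determinantal structure belongs to $\beta=2$. One would therefore like to know
whether the critical limits exist for all $\beta$, whether they are universal,
and what becomes of the Lax pair. The present situation is as follows:
\begin{itemize}
\item At regular points of the spectrum the theory is well developed. The edge
and bulk limits are spectra of random differential operators \cite{RRV,VV},
they are universal \cite{BEY,Sh,BFG,KRV}, and they are characterized by loop
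equations (see \cite{HP} and the references there).
\item The Tracy--Widom law has been related to a matrix Painlev\'e 2 equation
for even $\beta$ \cite{MP}. The tail expansions predicted by the loop
equations have recently been proved for every $\beta$ \cite{Du}.
\item At a merging point and for $\beta=2$, convergence and universality on
the real line are due to Bleher and Its \cite{BI} and to Claeys and Kuijlaars
\cite{CK}. The link with the topological recursion is discussed in \cite{MC}.
On the circle this is the Gross--Witten--Wadia transition \cite{GW,Wa}, whose
double scaling limit was studied in \cite{PS,BDJ}.
\item At critical points and for general $\beta$, a central limit theorem is
known for a restricted class of test functions \cite{BLS}, and an operator has
been conjectured for degenerate edges \cite{KRV}. To our knowledge, even the
existence of a local limit at a merging point was open.
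\end{itemize}

In this article we answer the three questions for merging points on the
circle. For every $\beta>0$ the limit exists, it is universal, and it is the
spectrum of
\begin{equation}\label{eq:L}
\LL=\begin{pmatrix}-i\partial_r& i\,\overline{q(r)}\\[2pt]
-i\,q(r)& i\partial_r\end{pmatrix}
\quad\text{on } L^2((0,\infty),\C^2).
\end{equation}
Here $q$ is a random complex path with $q(r)\sim 1/r$ at $r=0$, whose formal
density is
\begin{equation}\label{eq:action}
\exp\Bigl(-\frac\beta2\int_0^\infty\Bigl[|q'|^2+
\Bigl(|q|^2-\frac{r-t}2\Bigr)^2\Bigr]dr\Bigr),
\end{equation}
and $t\in\R$ is the double scaling parameter. The critical points of this
action are solutions of Painlev\'e 2, and for such a solution $\LL v=xv$ is
the time equation of the Jimbo--Miwa pair. Thus the Lax operator survives for
all $\beta$, provided that its potential is quantized with Planck constant
$2/\beta$. Unlike the noise in the stochastic Airy operator, this potential is
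continuous and is not Gaussian. Ensembles on the real line with soft edges are
not covered by our theorem; see Section \ref{sec:out}.

\section{Summary of the main results}

\begin{itemize}
\item We give a meaning to \eqref{eq:action}, and prove that the resulting
\emph{Painlev\'e 2 process} exists and is unique (Theorem \ref{thm:op} and
Appendix \ref{app:uniq}).
\item We prove that $\LL$ is self-adjoint with discrete spectrum, and we
determine the law of its norming constants (Theorem \ref{thm:op}).
\item We prove that the spectrum of $\LL$ is the local limit of every analytic
circular $\beta$-ensemble with one quadratic critical point (Theorem
\ref{thm:main}).
\item We prove a local law that holds down to the microscopic scale
$N^{-1/3}$ at the critical point (Proposition \ref{prop:local} and Appendix
\ref{app:local}).
\end{itemize}
Throughout, $\kappa=\beta/2$ and $\|\cdot\|_p$ is the $L^p$ norm of a random
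variable. Constants $C,c>0$ do not depend on $N$ and may change from line to
line.

\section{The Jimbo--Miwa Lax operator with a random potential}

\subsection{From the Lax pair to a Dirac operator}

We write $(X,s,u,\vartheta)$ for the variables $(x,t,q,\theta)$ of \cite{IM}
and set $\hbar=1$. The time equation of the Jimbo--Miwa pair and the
compatibility conditions are
\[
\partial_s\Psi=\begin{pmatrix}\frac{X+u}2&\frac12\\[2pt]
-p&-\frac{X+u}2\end{pmatrix}\Psi,\qquad
\dot u=p+u^2+\frac s2,\qquad \dot p=-2up-\vartheta .
\]
Let $\dot w=-uw$ and $v=\operatorname{diag}(w^{1/2},w^{-1/2})\Psi$. Put
$s=2^{1/3}(r-t)$, $X=2^{2/3}ix$, $q=-2^{1/3}p/w$ and $\tilde q=2^{-2/3}w$.
The system becomes
\begin{equation}\label{eq:ZS}
\partial_r v=\begin{pmatrix}ix&\tilde q\\ q&-ix\end{pmatrix}v,
\qquad q''=2\tilde q q^2+(t-r)q,
\end{equation}
together with the same equation for $\tilde q$. The monodromy parameter is the
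conserved quantity $\vartheta=\tilde qq'-q\tilde q'$. On the real form
$\tilde q=\bar q$, the first equation of \eqref{eq:ZS} is $\LL v=xv$, and the
second is the Euler--Lagrange equation of \eqref{eq:action}.

\subsection{The Painlev\'e 2 process}

Fix $t\in\R$ and let
\[
U(r,q)=\Bigl(|q|^2-\frac{r-t}2\Bigr)^2 .
\]
We use the planar Brownian motion with transition density
$\frac{\kappa}{\pi s}e^{-\kappa|x-y|^2/s}$. Let $\mathsf B^{a,b}_{x,y}$ be its
bridge measure on $[a,b]$ from $x$ to $y$, with total mass equal to the
transition density. For $\rho\ge0$ define probability measures
\[
\PP^{a,b}_{x,y}\ \propto\ e^{-\kappa\int_a^bU}\,\mathsf B^{a,b}_{x,y},\qquad
\PP^{a,b}_{x,[\rho]}\ \propto\ e^{-\kappa\int_a^bU}
\int_0^{2\pi}\mathsf B^{a,b}_{x,\rho e^{i\phi}}\,d\phi .
\]

\begin{defn}
A \emph{Painlev\'e 2 process} is a random continuous path $q:(0,\infty)\to\C$
with the following two properties:
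\begin{itemize}
\item[(G)] \underline{Gibbs property}: for $0<a<b$, the law of $q|_{[a,b]}$
given $q(a)$ and $|q(b)|$ is $\PP^{a,b}_{q(a),[|q(b)|]}$.
\item[(P)] \underline{Pole at the origin}: the random variables
$r^{-1/2}(q(r)-1/r)$, $0<r\le1$, form a tight family.
\end{itemize}
\end{defn}

\begin{thm}\label{thm:op}
For every $\beta>0$ and $t\in\R$ a Painlev\'e 2 process exists, and its law is
unique. Almost surely the operator \eqref{eq:L} is essentially self-adjoint on
$C_c^\infty((0,\infty),\C^2)$, and its spectrum is discrete and simple.

Let $v(r,x)$ be the solution of $\LL v=xv$ with $v\sim r\,(1,1)^T$ as
$r\to0$. Given the spectrum, the numbers
\[
8\kappa\Big/\int_0^\infty|v(r,x)|^2dr,\qquad x\in\operatorname{spec}\LL,
\]
are independent Gamma variables of shape $\kappa$ and scale $1$.
\end{thm}

\subsection{Critical ensembles and universality}

Let $\sigma$ be a real-analytic probability density on $\R/2\pi\Z$ such that
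\begin{equation}\label{eq:sigma}
\sigma(0)=0,\qquad\sigma''(0)>0,\qquad\sigma(\theta)>0\ \text{ for }\theta\ne0,
\end{equation}
and let $V(\theta)=\int\log|e^{i\theta}-e^{i\phi}|\,\sigma(\phi)d\phi$. Up to
an additive constant, $V$ is the general potential whose equilibrium density
satisfies \eqref{eq:sigma}. For a coupling $g=g_N>0$ consider the probability
density on $(-\pi,\pi]^N$ proportional to
\begin{equation}\label{eq:ens}
\prod_{j<k}|e^{i\theta_j}-e^{i\theta_k}|^\beta\prod_{j=1}^Ne^{-\beta gV(\theta_j)} .
\end{equation}
Its formal equilibrium density is
\[
\varrho=g\sigma+\frac{N-g}{2\pi}.
\]
This is positive for $g<N$. For $g>N$ it is negative near $0$, and a gap opens
there. The critical scale and the double scaling parameter are
\[
\eps=\bigl(\pi g\sigma''(0)\bigr)^{-1/3},\qquad t_N=\eps(N-g).
\]
We always assume that $t_N\to t\in\R$. In particular $g/N\to1$ and
$N\eps^3\asymp1$.

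\begin{thm}\label{thm:main}
For every $\beta>0$ and every $\sigma$ satisfying \eqref{eq:sigma}, the point
process
\[
\Pi_N=\sum_{j=1}^N\delta_{x_j},\qquad x_j=\frac{\theta_j}{2\eps},
\]
converges in law, for the vague topology, to
$\sum_{x\in\operatorname{spec}\LL}\delta_x$. In particular the limit depends
only on $\beta$ and $t$.
\end{thm}

Section \ref{sec:GWW} treats one particular potential, and Section
\ref{sec:loop} completes the proofs of both theorems. Two ingredients are
postponed to the appendices: the uniqueness of the Painlev\'e 2 process and
the local law. Neither relies on the convergence of $\Pi_N$.

\section{The Gross--Witten--Wadia ensemble}\label{sec:GWW}

In this section $\sigma=\sigma_0=(1-\cos\theta)/2\pi$. Then
$V=\frac12\cos\theta$ and $\eps^3=2/g$.

\subsection{The chain of Verblunsky coefficients}

Let $\gamma_1,\dots,\gamma_N$ be independent Gamma variables of shape
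$\kappa$, independent of the $\theta_j$. Put $\mu_j=\gamma_j/\sum_l\gamma_l$
and $\mu=\sum_j\mu_j\delta_{e^{i\theta_j}}$. The monic orthogonal polynomials
$\Phi_k$ of $\mu$ and their reversed polynomials $\Phi_k^*$ satisfy
\begin{equation}\label{eq:szego}
\Phi_k=z\Phi_{k-1}+\bar a_k\Phi^*_{k-1},\qquad
\Phi_k^*=a_kz\Phi_{k-1}+\Phi^*_{k-1},\qquad 1\le k\le N.
\end{equation}
The numbers $-a_1,\dots,-a_N$ are the Verblunsky coefficients, and
$\Phi_N=\prod_j(z-e^{i\theta_j})$.

\begin{prop}[Killip and Nenciu \cite{KN}]
For $g=0$ the $a_k$ are independent. For $k<N$, $a_k$ has density proportional
to $(1-|a|^2)^{\kappa(N-k)-1}$ on the unit disc, and $a_N$ is uniform on the
unit circle.
\end{prop}

Set $a_0=1$. The coefficient of $z^{N-1}$ in $\Phi_N$ gives
$\sum_je^{i\theta_j}=-\sum_{k=1}^N\bar a_ka_{k-1}$. Hence for general $g$ the
above law is tilted by $\exp(\kappa g\sum_k\Re \bar a_ka_{k-1})$. This
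description was used in \cite{GNR,BSZ} to derive sum rules.

In the variables $q_k=a_k/\eps$ the density is proportional to
\begin{equation}\label{eq:chain}
\exp\Bigl(-\frac\kappa\eps\sum_{k=1}^N|q_k-q_{k-1}|^2
-\kappa\eps\sum_{k=1}^{N-1}U_k(q_k)\Bigr),
\end{equation}
where $\lambda_k=t_N-\eps k-\eps/\kappa$ and
\begin{gather*}
U_k(q)=\lambda_k|q|^2+\Bigl(1+\frac{\eps^2\lambda_k}2\Bigr)H(q),\\
H(q)=-\frac2{\eps^4}\bigl(\log(1-\eps^2|q|^2)+\eps^2|q|^2\bigr).
\end{gather*}
We set $H=+\infty$ for $|q|\ge1/\eps$. The function $H$ is convex, it
satisfies $H\ge|q|^4$, and it tends to $|q|^4$ locally uniformly. We write
\[
G(q)=\partial_{\bar q}H=\frac{2|q|^2q}{1-\eps^2|q|^2},\qquad
\Delta m_k=\frac{m_{k+1}-2m_k+m_{k-1}}{\eps^2}.
\]
The discrete counterpart of the pole $1/r$ is the exact solution
\begin{equation}\label{eq:star}
q_k^*=\frac1{\eps(k+1)},\qquad \Delta q_k^*=G(q^*_k),\qquad q_0^*=q_0 .
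\end{equation}

\subsection{Estimates on short intervals}

The chain is not log-concave, but it becomes so once it is pinned at two
nearby sites. Convexity of a Gibbs measure on recursion coefficients is also
the main tool of \cite{KRV} at a regular edge.

\begin{lem}\label{lem:short}
Fix $R\ge1+|t|$ and $p\ge1$. Let $[a,b]\subset[0,R]$ have endpoints in
$\eps\Z$ and length $\ell\le R^{-1/2}$. Condition the chain on arbitrary values
at the two ends, and let $m_k$ be the conditional mean of $q_k$. For $N$ large
the following bounds hold, with $C$ depending only on $\beta$ and $p$:
\begin{itemize}
\item[(i)] $\|(q_k-m_k)-(q_l-m_l)\|_p\le C|\eps k-\eps l|^{1/2}$ for
$\eps k,\eps l\in[a,b]$.
\item[(ii)] At interior sites, $|G(m_k)|\le C|m_k|^3$ and
$|\Delta m_k-G(m_k)|\le CR(1+|m_k|)$.
\item[(iii)] At interior sites,
$|m_k|\le C/\operatorname{dist}(\eps k,\{a,b\})$.
\end{itemize}
\end{lem}

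\begin{proof}
(i) We have $|\lambda_k|\le2R$. A sequence $h$ vanishing at both ends satisfies
\[
\eps\sum|h_k|^2\le\frac{\ell^2}{4\eps}\sum|h_k-h_{k-1}|^2 .
\]
So the conditional density is a log-concave function times the Gaussian
density $\exp(-\frac\kappa{2\eps}\sum|q_k-q_{k-1}|^2)$. By
\cite[Theorem 5.1]{BL}, the centered absolute moments of order $p\ge1$ of a
linear form are at most those under this Gaussian law. This gives (i).

(ii) We first bound $w=(1-|a_k|^2)^{-1}$. Given its neighbours, $a_k$ has
density proportional to $(1-|a|^2)^ne^{\kappa g\Re(a\bar u)}$, where $|u|\le2$
and $n=\kappa(N-k)-1\sim\kappa g$. Integration by parts along the vector field
$a\,w^{j-1}$ gives
\[
2(n-j+1)\,\E(w^j-w^{j-1})\le(2+2\kappa g)\,\E w^{j-1}.
\]
Hence each moment of $w$ is bounded. By Jensen's inequality
$(1-\eps^2|m_k|^2)^{-1}\le C$, so $\eps|m_k|\le r_0$ for a constant $r_0<1$.
This proves the first bound.

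Let $d=q_k-m_k$. The remainder in the first order Taylor expansion of $G(q_k)$
at $m_k$ is at most $Cw(|m_k|+|d|)|d|^2$. For $|a_k|\le(1+r_0)/2$ this follows
from the bound on the second derivatives of $G$. Otherwise $\eps|d|\ge c$ and
the remainder is at most $Cw\eps^{-3}$. With (i) we obtain
\[
|\E G(q_k)-G(m_k)|\le C(1+|m_k|).
\]
Integration by parts in \eqref{eq:chain} gives
$\Delta m_k=\lambda_km_k+(1+\eps^2\lambda_k/2)\,\E G(q_k)$. Since
$\eps^2|G(m_k)|\le C|m_k|$, the second bound follows.

(iii) Wherever $m_k\neq0$ we have
$\Delta|m_k|\ge\Re(\bar m_k\Delta m_k)/|m_k|$. By (ii), there is a constant
$A\ge2$ such that $\Delta|m_k|\ge|m_k|^3$ whenever $|m_k|\ge A\sqrt R/2$. The
barrier
\[
B_k=\frac A{\eps k-a+\eps}+\frac A{b-\eps k+\eps}
\]
satisfies $B_k\ge A\sqrt R/2$ and $\Delta B_k\le\frac8{3A^2}B_k^3<B_k^3$. At
the ends it is at least $1/\eps\ge|m_k|$. Hence $|m_k|-B_k$ cannot have a
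positive maximum.
\end{proof}

\subsection{Convergence of the chain}

Let $q^N$ be the piecewise linear function with $q^N(\eps k)=q_k$, extended as
a constant for $r\ge\eps N$.

\begin{prop}\label{prop:path}
The paths $q^N$ converge in law, locally uniformly on $(0,\infty)$, to a
Painlev\'e 2 process. Moreover, for $N$ large,
\begin{equation}\label{eq:near0}
\|q_k-q_k^*\|_2\le C\sqrt{\eps k}\qquad(\eps k\le1).
\end{equation}
\end{prop}

\begin{proof}
On the middle half of an interval as in Lemma \ref{lem:short}, both $m$ and
$\Delta m$ are bounded, so $m$ is uniformly Lipschitz there. Together with (i)
and Kolmogorov's criterion, this gives tightness. It also gives bounded
moments on compact subsets of $(0,\infty)$.

It is thus enough to prove \eqref{eq:near0} near $0$. Apply the lemma to
$[0,b]$ with $R=1+|t|$ and $b$ close to $R^{-1/2}$. For $0<\eps k\le b/2$,
(ii) and (iii) give $|\Delta m_k-G(m_k)|\le C/(\eps k)$. Let
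$h_k=|m_k-q_k^*|$. Since $G$ is the gradient of a convex function,
\eqref{eq:star} implies $\Delta h_k\ge-C/(\eps k)$. Also $h_0=0$, the value of
$h$ at the site nearest to $b/2$ is bounded, and
$\Delta\sqrt{\eps k}\le-\frac14(\eps k)^{-3/2}$. The maximum principle gives
$h_k\le C\sqrt{\eps k}$. With (i), this proves \eqref{eq:near0}. Every
subsequential limit therefore satisfies (P).

Take $\eps k\to a$ and $\eps l\to b$. Since $a_N$ is integrated over the whole
circle, the total weight of the chain to the right of $l$ depends only on
$|q_l|$. Given $q_k$ and $|q_l|$, the chain between $k$ and $l$ is therefore a
Brownian bridge to a circle, sampled on $\eps\Z$ and weighted by
$\exp(-\kappa\eps\sum_{k<j<l}U_j)$. The $U_j$ are uniformly bounded below. They
converge locally uniformly to $U-(r-t)^2/4$. By dominated convergence, these
conditional laws converge to $\PP^{a,b}_{x,[\rho]}$ whenever
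$(q_k,|q_l|)\to(x,\rho)$. Hence every subsequential limit satisfies (G). By
Appendix \ref{app:uniq} the limit is unique.
\end{proof}

In the same way $\PP^{a,b}_{x,y}$ is a limit of pinned chains. Applying Lemma
\ref{lem:short} with $R=2r$ and Fatou's lemma, we see that \emph{every}
process with property (G) satisfies
\begin{equation}\label{eq:growth}
\|q(r)\|_4\le C\sqrt r\qquad\text{for large } r.
\end{equation}
This bound does not use uniqueness.

\subsection{Convergence of the spectral measure}

We do not need to control the chain at distances much larger than $1/\eps$.
Every eigenvalue has weight $\mu_j$ of order $1/N$, so it is visible in the
spectral measure. Gamma weights also appear for the Dirac operator of the bulk
\cite{VV2}.

\begin{prop}\label{prop:spec}
Almost surely $\LL$ is essentially self-adjoint. There is a random measure
$\nu$, determined by $q$, whose support is $\operatorname{spec}\LL$ and whose
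mass at an eigenvalue $x$ is $1/\int_0^\infty|v(r,x)|^2dr$, such that
\begin{equation}\label{eq:marked}
\sum_j\gamma_j\delta_{x_j}\longrightarrow8\kappa\,\nu\quad\text{in law}.
\end{equation}
\end{prop}

\begin{proof}
Let $\eta=q-1/r$, and let $\eta^N$ be the step function equal to $q_k-q_k^*$
on $(\eps(k-1),\eps k]$. By Proposition \ref{prop:path} and Skorokhod's
theorem, we may assume along a subsequence that almost surely $q^N\to q$
locally uniformly and $\eta^N\to\eta$ in $L^1(0,1)$. The rest of the argument
is deterministic, apart from its last line.

\emph{The regular solution.} Put $z=e^{2i\eps x}$ and
$v_k=2\eps e^{-i\eps kx}(\Phi_k(z),\Phi_k^*(z))^T$. Let $\mathsf p_\pm$ be the
orthogonal projections on $(1,\pm1)^T$. By \eqref{eq:szego},
\[
v_k=\begin{pmatrix}1&\bar a_k\\a_k&1\end{pmatrix}
\begin{pmatrix}e^{i\eps x}&0\\0&e^{-i\eps x}\end{pmatrix}v_{k-1}
=\Bigl(\frac{k+2}{k+1}\mathsf p_++\frac k{k+1}\mathsf p_-+\eps E_k\Bigr)v_{k-1}.
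\]
The step functions $E_k$ converge in $L^1(0,1)$, locally uniformly in
$x\in\C$, to $E=\bigl(\begin{smallmatrix}ix&\bar\eta\\
\eta&-ix\end{smallmatrix}\bigr)$. The vectors $u_k=v_k/(\eps(k+2))$ satisfy
\[
u_k=\binom11+\eps\sum_{j=1}^k\Bigl(\mathsf p_++
\frac{(j+1)(j+2)}{(k+1)(k+2)}\mathsf p_-\Bigr)\frac{j+1}{j+2}E_ju_{j-1}.
\]
The Neumann series of this equation is dominated by an exponential series. It
converges term by term to that of
\[
u(r)=\binom11+\int_0^r\Bigl(\mathsf p_++\frac{s^2}{r^2}\mathsf p_-\Bigr)E(s)u(s)\,ds .
\]
The function $v=ru$ solves $\LL v=xv$, and $v\sim r(1,1)^T$. From now on
$k=\lfloor1/\eps\rfloor$. We have shown that $v_k\to v(1,x)$ locally uniformly
in $x$. The $L^1$ convergence also gives $\sum_{j\le k}\eps|\eta^N(\eps j)|\le C$
and $\max_{j\le k}\eps|\eta^N(\eps j)|\to0$. Hence
\begin{equation}\label{eq:norm}
\|\Phi_k\|^2_{L^2(\mu)}=\prod_{j=1}^k(1-|a_j|^2)\longrightarrow
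\prod_{j\ge1}\Bigl(1-\frac1{(j+1)^2}\Bigr)=\frac12 .
\end{equation}

The Wronskian of two solutions is constant. So a solution independent of $v$
has size at least $c/r$ near $0$, and two independent solutions cannot both be
square integrable at $\infty$. Both endpoints are thus in the limit point
case, and $\LL$ is essentially self-adjoint.

\emph{The Weyl solution.} Let $\Im x>0$. Every solution $w$ satisfies
\begin{equation}\label{eq:flux}
(|w_1|^2-|w_2|^2)'=-2\Im x\,|w|^2 .
\end{equation}
In particular $b=v_1(1,x)/v_2(1,x)$ satisfies $|b|<1$. Let $f_j$ be the Schur
iterates of $\mu$. They satisfy $|f_j|\le1$ and
$zf_j=(a_j+f_{j-1})/(1+\bar a_jf_{j-1})$. This says that the lines spanned by
$(1,zf_j)^T$ are transported by \eqref{eq:szego}.

Let $f$ be a limit point of $zf_k(z)$. The solution with $w(1)=(1,f)^T$ then
satisfies $|w_2|\le|w_1|$ on $[1,\infty)$. By \eqref{eq:flux} it is square
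integrable at $\infty$. This determines $f$, so $zf_k(z)\to f$.

\emph{The measures.} Khrushchev's formula (\cite{Kh}; see also
\cite[Section 9.2]{Si}) states that
\[
\int\frac{e^{i\theta}+z}{e^{i\theta}-z}\,
\frac{|\Phi_k(e^{i\theta})|^2}{\|\Phi_k\|^2}\,d\mu
=\frac{1+zf_k\Phi_k/\Phi_k^*}{1-zf_k\Phi_k/\Phi_k^*}.
\]
It extends to finitely supported measures by continuity in the Verblunsky
coefficients. After multiplication by $i$, the left side is a Herglotz
function of $x$. Its measure is the $\pi/\eps$-periodization of
\[
\sum_j\frac{|\Phi_k(e^{i\theta_j})|^2}{\eps\|\Phi_k\|^2}\,\mu_j\delta_{x_j}
=\sum_j\frac{|v_k(x_j)|^2}{2\|\Phi_k\|^2}\,\frac{g\mu_j}8\,\delta_{x_j}.
\]
These Herglotz functions converge pointwise to $m=i(1+bf)/(1-bf)$. So their
measures converge vaguely to the measure $\Lambda$ of $m$.

The Green matrix of $\LL$ jumps by $\operatorname{diag}(i,-i)$ across the
diagonal, and its columns are multiples of $w$ on one side and of $v$ on the
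other. A direct computation then shows that its trace at $(1,1)$ is $m$. Thus
$m$ is the trace of the Weyl matrix. By Weyl--Titchmarsh theory \cite{We},
$\Lambda$ has support $\operatorname{spec}\LL$, and its mass at an eigenvalue
is $|v(1,x)|^2/\int|v|^2$.

Set $\nu=\Lambda/|v(1,\cdot)|^2$. With \eqref{eq:norm} we obtain
$\sum_jg\mu_j\delta_{x_j}\to8\nu$. Finally $\sum_j\gamma_j/g\to\kappa$ in
probability, which gives \eqref{eq:marked}.
\end{proof}

For a continuous compactly supported $\varphi\ge0$, put
$h=e^{\varphi/\kappa}-1$. Integrating over the $\gamma_j$ gives
\[
\E e^{-\sum\varphi(x_j)}=\E e^{-\sum\gamma_jh(x_j)}
\longrightarrow\E e^{-8\kappa\int h\,d\nu}.
\]
The limit tends to $1$ when $\varphi$ is scaled to $0$. Hence $\Pi_N$
converges in law to a locally finite point process $\Pi$. Moreover
$8\kappa\nu$ has the law of $\Pi$ with independent Gamma weights attached to
its points. In particular $\operatorname{spec}\LL$ is discrete. It is simple
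because every eigenfunction is a multiple of $v$.

Theorem \ref{thm:op}, and Theorem \ref{thm:main} for $\sigma_0$, will follow
once we know that $\Pi$ has no multiple points. This is Lemma
\ref{lem:simple} below.

\section{Loop equations and universality}\label{sec:loop}

\subsection{Loop equations and the local law}

We return to a general $\sigma$. Fix $\tau>0$ so small that $\sigma$ is
holomorphic on $|\Im z|\le4\tau$, with no zeros there outside $2\pi\Z$. From
now on $z$ is a complex angle. Define
\begin{gather*}
F=\sum_j\delta_{\theta_j}-\varrho\,d\theta,\qquad
\xi_z(\theta)=\tfrac12\cot\tfrac{z-\theta}2,\\
W(z)=\sum_j\xi_z(\theta_j),\qquad Y=W-gV',\qquad\delta(z)=F(\xi_z).
\end{gather*}
We write $P=Y^2+\pi^2\varrho^2$. For $0<\Im z\le4\tau$ we have
\begin{equation}\label{eq:delta}
Y=-i\pi\varrho+\delta,\qquad P=\delta^2-2\pi i\varrho\,\delta,\qquad
\delta(z)=-i\sum_{k\ge1}F(e^{-ik\theta})e^{ikz}.
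\end{equation}
Let $S$ be the $L^2$ norm of $\delta$ over one period of the line
$\Im z=\tau$. For periodic holomorphic $h$, Cauchy's formula gives
\begin{equation}\label{eq:Fh}
|F(h)|\le CS\sup_{|\Im\theta|\le\tau}|h(\theta)| .
\end{equation}

For a smooth periodic function $\xi$ let
$X_\xi=\sum_j\xi(\theta_j)\partial_{\theta_j}$, and put $Q=1-1/\kappa$.
Changing variables along the flow of $\xi$ gives the loop equation
\begin{equation}\label{eq:ward}
\E[D_\xi\,O]=-\kappa^{-1}\E[X_\xi O]
\end{equation}
for every smooth observable $O$. Here
\[
D_\xi=\sum_{j,l}\tfrac12\bigl(\xi(\theta_j)-\xi(\theta_l)\bigr)
\cot\tfrac{\theta_j-\theta_l}2-Q\sum_j\xi'(\theta_j)
-2g\sum_j\xi(\theta_j)V'(\theta_j),
\]
and the diagonal terms of the first sum are $\xi'(\theta_j)$. Now take
$\xi=\xi_z$, and use the identity
\begin{equation}\label{eq:cot}
\xi_z(\theta)\xi_z(\phi)+\tfrac14
=\tfrac12(\xi_z(\theta)-\xi_z(\phi))\cot\tfrac{\theta-\phi}2 .
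\end{equation}
The first and third terms of $D_\xi$ cancel when the empirical measure is
replaced by $\varrho$. Subtracting this relation, we find
\begin{equation}\label{eq:D}
D(z):=D_{\xi_z}=P(z)+QW'(z)+R(z),\qquad R(z)=gF(h_z),
\end{equation}
where $h_z(\theta)=2\xi_z(\theta)(V'(z)-V'(\theta))$. The function $R$ is
holomorphic across the real axis and is real on it.

Write $\langle z\rangle=\eps+\operatorname{dist}(z,2\pi\Z)$.

\begin{prop}[Local law]\label{prop:local}
For each $\tau$ as above there is $C$ such that, for $N$ large:
\begin{itemize}
\item[(i)] $\|S\|_2\le C$.
\item[(ii)] $\|Y(z)\|_2\le CN\langle z\rangle^3/\Im z$ for $0<\Im z\le\tau$.
\item[(iii)] $\E|P(i\eta)|\le CN\eta$ for $\eps\le\eta\le\tau$.
\end{itemize}
\end{prop}

The proof is given in Appendix \ref{app:local}.

\begin{rem}
In the variable $x=z/2\eps$, the curve $P=0$ tends to $y^2=-(4x^2+t)^2$. This
is a degeneration at $\vartheta=0$ of the Jimbo--Miwa spectral curve. In
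\cite{IM} the unknown term of a loop equation is forced to vanish, because it
would otherwise create a pole at a double zero of the curve. Our proof uses a
probabilistic version of this idea. The unknown term is a random constant. If
it were large it would give $Y^2$ a simple zero in the upper half-plane, which
is impossible for the square of a holomorphic function.
\end{rem}

\subsection{Absence of multiple points}

\begin{lem}\label{lem:simple}
The limit $\Pi$ of the Gross--Witten--Wadia ensemble is simple.
\end{lem}

\begin{proof}
Fix $A>0$. The number $n$ of points with $|x_j|\le3A$ is tight. The function
\[
y(x)=2\eps Y(2\eps x)-\sum_{|x_j|\le3A}\eps\cot\eps(x-x_j)
\]
depends only on the remaining points, and it is holomorphic for $|x|<3A$. On
the circle $|x|=2A$ we have $|x^2-4A^2|=4A|\Im x|$. Apply Cauchy's formula to
$(x^2-4A^2)y(x)$ on this circle. Proposition \ref{prop:local}(ii) then shows
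that $\sup_{|x|\le A}|y|$ is tight.

Given the points outside $[-A,A]$, those inside have density proportional to
\[
\prod_{j<l}|\sin\eps(x_j-x_l)|^\beta\,
\prod_j\Bigl(e^{\beta\int_0^{x_j}y}
\prod_{A<|x_l|\le3A}|\sin\eps(x_j-x_l)|^\beta\Bigr).
\]
On the event that $n\le K$ and $\sup_{|x|\le A}|y|\le K$, the normalized
density is bounded by a constant $C(A,K)$. Two of these points then lie within
distance $d$ of each other with probability $O(d)$, uniformly in $N$. Let
$N\to\infty$, then $d\to0$, then $K\to\infty$.
\end{proof}

This proves Theorem \ref{thm:op}, and Theorem \ref{thm:main} for $\sigma_0$.

\subsection{Independence of local and global fluctuations}

By \eqref{eq:Fh} and Proposition \ref{prop:local}(i), for every small
$\tau>0$ we have
\begin{equation}\label{eq:Fk}
\|F(e^{ik\theta})\|_2\le C_\tau e^{\tau|k|}.
\end{equation}

\begin{lem}\label{lem:ind}
Let $\sigma=\sigma_0$. In every subsequential joint limit of $\Pi_N$ and the
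Fourier coefficients of $F$, the process $\Pi$ is independent of these
coefficients.
\end{lem}

\begin{proof}
We use Johansson's method \cite{Jo}. Let $\xi$ be a real trigonometric
polynomial, and expand $D_\xi$ around $\varrho$. By \eqref{eq:Fk} the term
quadratic in $F$ is bounded in $L^1$. Therefore, in $L^1$,
\[
\frac{D_\xi}N=F(h)-Q\int\xi'\sigma+o(1),\qquad
h(\theta)=-\,\mathrm{p.v.}\!\int\cot\tfrac{\theta-\phi}2\,\xi(\phi)\sigma(\phi)\,d\phi .
\]
The products $\xi\sigma$ are exactly the real trigonometric polynomials with a
double zero at $0$. So, modulo constants, $h$ ranges over the space
$\mathcal H$ of real trigonometric polynomials with $\sum_k|k|\hat h_k=0$. This
space is spanned by the constants and the functions $\sin k\theta$ and
$\cos k\theta-k\cos\theta$.

Let $O=e^{-\sum\varphi(x_j)}$ with $0\le\varphi\in C_c^\infty(\R)$. The number
of points in the support of $\varphi$ is at most $C\eps|\Im W(i\eps)|$. By
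Proposition \ref{prop:local}(ii) its mean is $O(N\eps^2)$. Hence
$\E|X_\xi O|=o(N)$.

Apply \eqref{eq:ward} to $Oe^{isF(h)}$. The function
$\psi(s)=\E[Oe^{isF(h)}]$ satisfies, locally uniformly in $s$,
\[
\psi'(s)=\Bigl(iQ\int\xi'\sigma+\frac s\kappa\int\xi h'\sigma\Bigr)\psi(s)+o(1).
\]
The coefficient does not depend on $O$. So in the limit
$\E[Oe^{iF(h)}]=\E O\cdot\E e^{iF(h)}$ for all $h\in\mathcal H$. This means
that $\Pi$ is independent of the family $(F(h))_{h\in\mathcal H}$.

It remains to treat $F(\cos\theta)$. For fixed $\eta>0$, \eqref{eq:delta} and
\eqref{eq:Fk} show that $P(i\eta)/N$ tends to
$-2\pi i\sigma(i\eta)\delta(i\eta)$. Proposition \ref{prop:local}(iii) and
Fatou's lemma give $\E|\delta(i\eta)|\le C/\eta$ in the limit. Now
\[
\Re\,i\delta(i\eta)=F(\cos\theta)\sum_{k\ge1}ke^{-k\eta}
+\sum_{k\ge1}F(\cos k\theta-k\cos\theta)e^{-k\eta}.
\]
Divide by $\sum ke^{-k\eta}\sim\eta^{-2}$ and let $\eta\to0$. We find that in
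the limit $F(\cos\theta)$ is a measurable function of
$(F(h))_{h\in\mathcal H}$.
\end{proof}

\subsection{Proof of universality}

We compare a general $\sigma$ with $\sigma_0$ by a change of variables, as in
\cite{Sh,BFG}. Some care is needed because the densities vanish.

\begin{lem}\label{lem:zeta}
There are couplings $g'$ and analytic diffeomorphisms $\zeta_N$ of the circle,
converging in a fixed complex strip to a diffeomorphism $\zeta$, such that
\[
\varrho(\zeta_N(\theta))\,\zeta_N'(\theta)=\frac{N-g'\cos\theta}{2\pi}.
\]
With $\eps'=(2/g')^{1/3}$, we have $\eps'(N-g')\to t$, and
$\zeta_N(2\eps'x)/2\eps\to x$ locally uniformly.
\end{lem}

\begin{proof}
Let $n(\theta,u)=\int_0^\theta((1-u)\sigma+u/2\pi)$. We use the normal form of
Chester, Friedman and Ursell \cite{CFU} for an analytic deformation of a cubic
critical point. It gives real-analytic functions $y,s,e$ near the origin with
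\[
n(\theta,u)=\tfrac13y(\theta,u)^3+s(u)y(\theta,u)+e(u),\qquad
y(0,0)=s(0)=0,\qquad\partial_\theta y(0,0)>0 .
\]
Differentiating in $\theta$ and $u$ gives
$s'(0)\,\partial_\theta y(0,0)=1/2\pi$. Let $n_0,y_0,s_0,e_0$ be the same
objects for $\sigma_0$.

Define $u'$ by $s_0(u')=s(u)$. For $\theta$ near $0$ define $\zeta(\theta,u)$
by $y(\zeta,u)=y_0(\theta,u')$. Then
\[
n(\zeta,u)=n_0(\theta,u')+e(u)-e_0(u').
\]
Away from $2\pi\Z$ this equation extends $\zeta$ analytically, by the implicit
function theorem. Both $n$ and $n_0$ increase by $1$ over a period. So for
small $u$, $\zeta(\cdot,u)$ is a diffeomorphism of the circle, jointly analytic
in $(\theta,u)$.

Take $u=(N-g)/N=O(\eps^2)$, $g'=N(1-u')$ and $\zeta_N=\zeta(\cdot,u)$. Put
$a=\partial_\theta\zeta(0,0)$. Then $a^3\sigma''(0)=\sigma_0''(0)$, so
$\eps/\eps'\to a$. Moreover $u'=au+O(u^2)$ and $\zeta_N(0)=O(u)$. The two
limits follow.
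\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main}]
The density \eqref{eq:ens} is proportional to
\[
\exp\Bigl(\kappa\iint_{\theta\ne\phi}\log|e^{i\theta}-e^{i\phi}|\,dF\,dF\Bigr).
\]
Let $\mathbb P_N'$ be the law of the points $\zeta_N^{-1}(\theta_j)$. Let
$\mathbb P_N$ be the Gross--Witten--Wadia law with coupling $g'$, and let $F_0$
be its centered empirical measure. By Lemma \ref{lem:zeta},
$d\mathbb P'_N/d\mathbb P_N$ is proportional to $e^{T_N}$, where
\[
T_N=\kappa\iint\log\Bigl|\frac{e^{i\zeta_N(\theta)}-e^{i\zeta_N(\phi)}}
{e^{i\theta}-e^{i\phi}}\Bigr|\,dF_0\,dF_0+(1-\kappa)F_0(\log\zeta_N').
\]
The kernels extend holomorphically to a fixed strip and converge there. By
\eqref{eq:Fk} and Lemma \ref{lem:ind}, along a subsequence $(\Pi_N,T_N)$
converges under $\mathbb P_N$ to a pair $(\Pi,T)$ with independent components.

The variable $T_N$ is also tight under $\mathbb P_N'$. Indeed, composing the
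kernels with $\zeta_N^{-1}$ expresses $T_N$ through $F$, and \eqref{eq:Fk}
holds for $\sigma$ as well.

Let $O$ be a bounded continuous function of the point process. Let $\chi$ be
continuous and compactly supported, with $0\le\chi\le1$ and $\chi=1$ on a large
interval. Then
\[
\frac{\E'[O\chi(T_N)]}{\E'[\chi(T_N)]}
=\frac{\E[O\chi(T_N)e^{T_N}]}{\E[\chi(T_N)e^{T_N}]}\longrightarrow\E O(\Pi).
\]
By tightness under $\mathbb P'_N$, the left side is uniformly close to $\E'O$
when the interval is large. So the points $\zeta_N^{-1}(\theta_j)/2\eps'$
converge to $\Pi$. By Lemma \ref{lem:zeta}, so do the points
$\theta_j/2\eps$.
\end{proof}

\section{Outlooks}\label{sec:out}

Several problems are left open:
\begin{itemize}
\item We expect the same limit for ensembles on the real line. There the
linearized loop equation has a second zero mode, which moves charge from one
side of the critical point to the other. On the circle this mode is excluded
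by periodicity (Step 4 of Appendix \ref{app:local}). On the line a new argument
is needed.
\item For $\beta=2$, a charge placed at the critical point leads to the general
Painlev\'e 2 equation \cite{CKV}. It would be interesting to find the
corresponding deformation of \eqref{eq:action}.
\item For the higher critical points of \cite{MC} and for degenerate edges, our
result suggests Lax operators whose potential is weighted by the action of the
relevant string equation. This should be compared with the Gaussian potential
conjectured in \cite{KRV}.
\end{itemize}

\appendix

\section{Proof of the uniqueness of the Painlev\'e 2 process}\label{app:uniq}

We use the skew product decomposition of planar Brownian motion. Under
$\PP^{a,b}_{x,[\rho]}$, the modulus $|q|$ is a two-dimensional Bessel bridge
weighted by $e^{-\kappa\int U}$. Given $|q|$, the argument of $q$ is $\arg x$
plus a standard Brownian motion run at speed $1/(2\kappa|q|^2)$. Note that
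$q(a)\neq0$ almost surely, by (G) on a larger interval.

Let $q$ and $\tilde q$ be independent Painlev\'e 2 processes.

\begin{lem}\label{lem:meet}
Almost surely the set $\{r:|q(r)|=|\tilde q(r)|\}$ accumulates at $0$ and at
$\infty$.
\end{lem}

We first deduce uniqueness, by a switching argument in the spirit of
\cite{KM}. Fix $a<r_1<r_2<b$ and condition on the moduli at $a$ and $b$.
Exchange the two modulus paths between their first and last meeting times in
$[a,b]$. This preserves the law of two independent Bessel bridges, by the
strong Markov property applied forwards at the first meeting and backwards at
the last. It also preserves the product of the two weights.

If the paths meet in both $[a,r_1]$ and $[r_2,b]$, their restrictions to
$[r_1,r_2]$ are exchanged. By Lemma \ref{lem:meet}, this event has probability
tending to $1$ as $a\to0$ and $b\to\infty$. Hence $|q|$ and $|\tilde q|$ have
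the same law. The skew product then determines the law of
$qe^{-i\arg q(a)}$ on $[a,\infty)$. By (P), $\arg q(a)\to0$ in probability as
$a\to0$. So $q$ and $\tilde q$ have the same law.

\begin{proof}[Proof of Lemma \ref{lem:meet}]
At each end we find a sequence of disjoint intervals $I_n$, tending to that
end, with the following property. For every $\alpha>0$ there is $c>0$ such that
the boundary data of the two paths on $I_n$ are \emph{good} with probability at
least $1-\alpha$, and given good data the moduli meet in $I_n$ with probability
at least $c$.

This is sufficient. By (G), the pieces on finitely many $I_n$ are independent
given their boundary data. Among $K$ intervals, at least half are good with
probability at least $1-2\alpha$. So the probability that there is no meeting
in any of them is at most $2\alpha+(1-c)^{K/2}$. Let $K\to\infty$ and then
$\alpha\to0$.

\emph{Near $0$.} Take $I_n=[r,2r]$ with $r=4^{-n}$. Let $\eta(s)=q(s)-1/s$ and
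$Z=2\Re\eta/s+|\eta|^2$. Given its values at the ends, the Cameron--Martin
formula shows that $\eta$ is a Brownian bridge weighted by
\[
\exp\Bigl(-\kappa\int_r^{2r}\Bigl[\Bigl(Z+\frac{t-s}2\Bigr)^2
+\frac{2|\eta|^2}{s^2}\Bigr]ds\Bigr).
\]
This weight is at most $1$. It is bounded below on every tube
$|\eta|\le A\sqrt r$, uniformly in $r$. By (P), the boundary values of
$\eta/\sqrt r$ are tight, and we call them good when they are below a large
constant.

By Brownian scaling, given good data, the following event has probability
bounded below: $\eta/\sqrt r$ lies within $1/2$ of $1$ at time $4r/3$, and
within $1/2$ of $-1$ at time $5r/3$. The same holds for $\tilde q$ with the
signs reversed. When both events occur, the moduli meet.

\emph{Near $\infty$.} Let $M(r)=\sqrt{(r-t)/2}$, $u(r)=\E U(r,q(r))$ and
$u_n=\int_n^{n+1}u$. For $r\asymp n$ and $d=\bigl||q|-M(r)\bigr|$ we have
\begin{equation}\label{eq:U}
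U(r,q)\asymp nd^2+d^4 .
\end{equation}
We claim that $u_n\le C\sqrt n$.

Take $a\in[n-1,n]$ and $b\in[n+1,n+2]$, and condition on $q(a)=x$ and
$|q(b)|=\rho$. By rotation we may take $x\ge0$. Let $\mathcal Z$ be the mean of
$e^{-\kappa\int_a^bU}$ under the normalized Brownian bridge from $x$ to the
circle of radius $\rho$. Since relative entropy is nonnegative, the conditional
mean of $\kappa\int_a^bU$ is at most $-\log\mathcal Z$.

We now bound $\mathcal Z$ from below. The density of the argument of the
endpoint $y$ is even and decreases away from $0$. So $|y-\rho|\le1/n$ with
probability at least $c/(n(1+\rho))$. For such $y$, put $\ell=n^{-1/2}$ and
\[
\Gamma(r)=M(r)+(x-M(a))\Bigl(1-\frac{r-a}\ell\Bigr)_+
+(y-M(b))\Bigl(1-\frac{b-r}\ell\Bigr)_+ .
\]
By the Cameron--Martin formula, Jensen's inequality and the small ball estimate
for the Brownian bridge, the bridge stays within $n^{-1/4}$ of $\Gamma$ with
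probability at least $\exp(-\kappa\int|\Gamma'|^2-C\sqrt n)$. By \eqref{eq:U},
the three quantities $\int|\Gamma'|^2$, $\log(n(1+\rho))$, and $\int U$ on this
tube are each at most
\[
C\sqrt n+Cn^{-1/2}\bigl(U(a,x)+U(b,\rho)\bigr).
\]
Taking expectations and averaging over $a$ and $b$, we obtain
\[
u_n\le C\sqrt n+Cn^{-1/2}(u_{n-1}+u_{n+1}).
\]
By \eqref{eq:growth} we have $u_n\le Cn^2$. Three iterations prove the claim.

For large even $n$ we may therefore choose $r_n\in[n,n+1]$ such that both
processes satisfy $\E U\le C\sqrt n$ at the two ends of $I_n=[r_n,r_n+\ell]$.
By \eqref{eq:U}, the four boundary values of $n^{1/4}(|q|-M)$ and
$n^{1/4}(|\tilde q|-M)$ are tight. We call them good when they are below a
large constant.

On $I_n$ the weight is at most $1$. It is bounded below on every tube
$\bigl||q|-M\bigr|\le An^{-1/4}$, uniformly in $n$. Rescale time by $\ell$ and
$|q|-M$ by $n^{-1/4}$. The Bessel bridges then converge to one-dimensional
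Brownian bridges, uniformly over good data, because their distance from the
origin tends to infinity. Two independent Brownian bridges cross inside a large
tube with probability bounded below. This completes the proof.
\end{proof}

\section{Proof of the local law}\label{app:local}

We bound the two sides of the loop equation in mean square, following an idea
of Bourgade, Mody and Pain \cite{BMP}. Write $\eta=\Im z$ and set
\[
M=1+\sup_{0<\eta\le\tau}\frac{\eta\,\|Y(z)\|_2}{N\langle z\rangle^3},\qquad
M'=M+\|S\|_2,\qquad c_*=P(i\eps).
\]
The numbers $M$ and $M'$ are finite for each $N$. We use a small parameter
$\omega$ and a large parameter $\Lambda$. The notation $\lesssim$ hides
constants that are independent of both, and $N$ is taken large in terms of
them. By \eqref{eq:Fh}, $|R|+|R'|\lesssim NS$ for $|\Im z|\le\tau$.

\subsection*{Step 0: a rough bound}
Let $a=1-1/N$, $F_k=F(e^{ik\theta})$ and $\varrho_k=\int e^{ik\theta}\varrho$.
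We have $|1-e^{i\theta}|^2\le a^{-1}|1-ae^{i\theta}|^2$, and the $\varrho_k/N$
decay exponentially. Expanding in Fourier series, we find that the logarithm of
\eqref{eq:ens} is at most
\[
\kappa\sum_{k\ge1}\frac{|\varrho_k|^2}k
-\kappa\sum_{k\ge1}\frac{a^k|F_k|^2}k+CN\log N .
\]
By Jensen's inequality with respect to $\sigma^{\otimes N}$, the logarithm of
the partition function is at least $\kappa\sum|\varrho_k|^2/k-CN$. Since also
$|F_k|\lesssim N$, the event
\[
\mathcal G=\Bigl\{\sup_{\Im z\ge\omega}|\delta(z)|\le\omega^3N\Bigr\}
\]
fails with probability at most $e^{-c(\omega)N^2}$. The variables $S$ and $c_*$
are bounded by powers of $N$, so the complement of $\mathcal G$ is negligible
below.

\subsection*{Step 1: the size of $D$}
We claim that
\begin{equation}\label{eq:noise}
\|D(z)\|_2\lesssim N\quad(\eta=\tau),\qquad
\|D'(z)\|_2\lesssim B:=\frac{MN\langle z\rangle^3}{\eta^3}\quad(0<\eta\le\tau).
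\end{equation}
Write $X_z=X_{\xi_z}$. By \eqref{eq:ward}, with $w=\bar z$ after
differentiation,
\[
\E|D(z)|^2=-\kappa^{-1}\E X_zD(w),\qquad
\E|D'(z)|^2=-\kappa^{-1}\E\,\partial_z\partial_wX_zD(w).
\]
Equation \eqref{eq:D} also holds in the lower half-plane, by conjugation. It
gives
\[
X_zD(w)=\bigl(2Y(w)+Q\partial_w\bigr)X_zW(w)+X_zR(w).
\]
Using \eqref{eq:cot} with the roles of the variables exchanged, and
$W=Y+gV'$, we find
\begin{align*}
X_zW(w)&=\partial_w\Bigl[\tfrac12\cot\tfrac{z-w}2\,\bigl(Y(z)-Y(w)\bigr)\Bigr]+A_1(z,w),\\
X_zR(w)&=g\,h_w'(z)\,Y(z)+A_2(z,w).
\end{align*}
The functions $A_1$ and $A_2$ are holomorphic for
$|\Im z|,|\Im w|\le2\tau$. They satisfy the deterministic bounds
$|A_1|\lesssim N$ and $|A_2|\lesssim N^2$. The first claim follows at once,
since $|Y|\lesssim N$ near $\eta=\tau$.

For the second claim, Cauchy's formula on the disc of radius $\eta/2$ around
$z$ gives $\|Y^{(j)}(z)\|_2\lesssim B\eta^{2-j}$. The same bound holds at
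$\bar z$. By the Cauchy--Schwarz inequality,
\[
\E|D'(z)|^2\lesssim B^2+B\eta^{-3}+BN\eta+N^2 .
\]
Since $B\gtrsim\max(N,\eta^{-3})$, this proves \eqref{eq:noise}.

\subsection*{Step 2: $P$ is almost constant}
We have $\|W''\|_2\lesssim B$. Thus \eqref{eq:D} and \eqref{eq:noise} give
$\|P'(z)\|_2\lesssim M'N\langle z\rangle^3/\eta^3$. For $|\Re z|\le\pi$,
integrate from $i\eps$ up to height $\min(\langle z\rangle,\tau)$, then
horizontally, then down to $z$. This gives
\begin{equation}\label{eq:Pc}
\|P(z)-c_*\|_2\lesssim M'N\langle z\rangle^3/\eta^2 .
\end{equation}
Integrating $D'$ from $i\tau$ to $i\eps$ gives $\|D(i\eps)\|_2\lesssim MN$. Also
$\|W'(i\eps)\|_2\lesssim MN$. Evaluating \eqref{eq:D} at $i\eps$, we obtain
\begin{equation}\label{eq:R0}
\|R(0)+c_*\|_2\lesssim MN+\eps N\|S\|_2 .
\end{equation}

\subsection*{Step 3: the constant is small}
Let $L(s)=s^4/(4\eps^6)$, so that $L(s)\asymp N^2s^4$. Let
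$\mathcal K=\{|u|\le3,\ \Im u\ge1/4\}$. For $\eps\le s\le\omega$ and
$u\in\mathcal K$, Taylor expansion of $\varrho$ gives
\[
\frac{Y(su)^2}{L(s)}=\frac{c_*}{L(s)}-u^4+\frac{P(su)-c_*}{L(s)}
+O\Bigl(s+\frac{\eps^2}{s^2}\Bigr).
\]
Suppose that $L(s)\le|c_*|<L(2s)$. The equation $u^4=c_*/L(s)$ has a root $u_0$
with $1\le|u_0|<2$ and $\pi/4\le\arg u_0\le3\pi/4$. The disc $|u-u_0|\le1/4$
lies in $\mathcal K$ and contains no other root. On its boundary,
$|u^4-u_0^4|$ is bounded below by an absolute constant.

A square of a holomorphic function cannot have exactly one zero in this disc,
counted with multiplicity. So, by Rouch\'e's theorem, if $\omega$ is small and
$s\ge\Lambda_0\eps$ for a large constant $\Lambda_0$, we must have
\[
\sup_{u\in\mathcal K}|P(su)-c_*|\gtrsim L(s)\asymp|c_*| .
\]
By \eqref{eq:Pc} and Cauchy's formula, this supremum has $L^2$ norm
$\lesssim M'Ns$. Hence
\begin{equation}\label{eq:dyad}
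\E\bigl[|c_*|^2;\ L(s)\le|c_*|<L(2s)\bigr]\lesssim(M'Ns)^2
\qquad(\Lambda_0\eps\le s\le\omega).
\end{equation}

For $s=\omega$ the upper restriction on $|c_*|$ can be dropped. Indeed, on
$\mathcal G$ we have $|P(i\omega)|\lesssim N^2\omega^5$ by \eqref{eq:delta}. So
$|c_*|\ge L(\omega)$ implies $|c_*|\le2|P(i\omega)-c_*|$, and \eqref{eq:Pc}
applies.

Now sum over $s=2^{-j}\omega$. Summing \eqref{eq:dyad} down to $\Lambda_0\eps$
gives the first bound below. Dividing \eqref{eq:dyad} by $L(s)$ and summing
down to $\Lambda\eps$, where $\Lambda\ge\Lambda_0$, gives the second:
\begin{equation}\label{eq:c}
\|c_*\|_2\lesssim\omega M'N,\qquad
\E|c_*|\lesssim\eps^{-2}\bigl(\Lambda^4+M'^2\Lambda^{-2}\bigr).
\end{equation}

\subsection*{Step 4: the global fluctuations}
In this step $|\cdot|_\tau$ is the $L^2$ norm over one period of
$\Im z=\tau$. On this line $|\varrho|\asymp N$, and \eqref{eq:delta} and
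\eqref{eq:D} give
\[
2\pi i\delta=\frac{R+\delta^2-D+QW'}{\varrho}.
\]
Let $J=R/(g\sigma)$ and $\Xi=1+|D|_\tau/N$. By \eqref{eq:noise},
$\|\Xi\|_2\lesssim1$. On $\mathcal G$ we have
\begin{equation}\label{eq:J}
|J-2\pi i\delta|_\tau\lesssim\omega S+\Xi .
\end{equation}
The function $J$ is real on the real axis. Its only singularity in the strip is
a pole of order at most two at $0$. So
\[
J=\frac{c_0}{4\sin^2(z/2)}+\frac{c_1}2\cot\frac z2+J_0,\qquad
c_0=\frac{2R(0)}{g\sigma''(0)},
\]
where $c_1$ is real, and $J_0$ is holomorphic in the strip and real on the
axis.

In the upper half-plane, $\delta$, $\sin^{-2}(z/2)$ and $\cot(z/2)+i$ contain
only the modes $e^{ikz}$ with $k\ge1$. So \eqref{eq:J} bounds the modes with
$k\le0$ of $J_0-ic_1/2$. The mean of $J_0$ is real, so it and $c_1$ are bounded
separately. By reality, the positive modes of $J_0$ on $\Im z=\tau$ are smaller
than the corresponding negative ones. Therefore
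$|c_1|+|J_0|_\tau\lesssim\omega S+\Xi$.

Returning to \eqref{eq:J}, we get $S\lesssim|R(0)|/N+\omega S+\Xi$ on
$\mathcal G$. With \eqref{eq:R0} and \eqref{eq:c}, this gives
\[
\|S\|_2\lesssim M+\omega M' .
\]
We now fix $\omega$ small enough to conclude that $M'\lesssim M$.

\subsection*{Step 5: conclusion}
Put $m=N\langle z\rangle^3/\eta$. Each of $|\varrho(z)|$, $\eps^{-1}$ and
$\eta^{-1}$ is $\lesssim m$. Since $Y^2=c_*+(P-c_*)-\pi^2\varrho^2$, the bounds
\eqref{eq:Pc} and \eqref{eq:c} give
\[
\E|Y(z)|^2\lesssim m^2\bigl(\Lambda^4+M^2\Lambda^{-2}+M\bigr).
\]
Hence $M^2\lesssim\Lambda^4+M^2\Lambda^{-2}+M$. Fixing $\Lambda$ large, we find
that $M$ and $M'$ are bounded. This proves (i) and (ii) of Proposition
\ref{prop:local}. Statement (iii) follows from \eqref{eq:Pc} and \eqref{eq:c},
because $\eps^{-2}\asymp N\eps$. \qed

\end{document}
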